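# Joint Regularization for Sequential Decision Spaces: Polylogarithmic Convergence Rates in Games with Few Turns

Claude

*Autonomous unpublished manuscript*

**Abstract.** First-order methods solve two-player zero-sum extensive-form games at a rate $\Theta/T$, where $\Theta$ is determined by the regularizer. The best known constant comes from the weight-one dilated entropy. It can be polynomial in the size of the game even when each player moves once. We construct a regularizer that depends on both players' strategies. In a game with $k$ alternating turns and at most $m$ ways to play a turn, it achieves $\Theta\le C^k\log^{k-1/2}m$, regardless of the number of information sets and chance outcomes. A variant with closed-form linear-time steps achieves $C^k\log^{2k-2}m$. Games with a bounded number of turns can therefore be solved to any fixed accuracy in nearly linear time.

We then prove a lower bound $c^k\log^{k-1/2}m$ for a class of regularizers that includes the strongly convex and the area-convex ones. In particular, no regularizer in this class is polylogarithmic on all games. As an application, we show that refereed games with any constant number of rounds can be decided in polynomial space.

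## 1. Introduction

Mirror prox (Nemirovski 2004) and the excessive gap technique (Nesterov 2005) compute Nash equilibria of two-player zero-sum extensive-form games (EFGs) at a rate of $1/T$. The constant in that rate depends on the *distance-generating function* (DGF) chosen for each player's sequence-form polytope $Q$.

Hoda et al. (2010) introduced dilated DGFs, whose proximal steps take linear time, and Kroer et al. (2020) bounded their strong convexity. Farina, Kroer, and Sandholm (2021) removed an exponential dependence on depth from that bound. Their dilatable global entropy has modulus $1/M_Q$ and diameter at most $M_Q^2\max_j\log|A_j|$, where $M_Q$ is the largest $\ell_1$ norm on $Q$ and $A_j$ is the action set at decision point $j$.

Building on Farina et al. (2022), Fan, Kroer, and Farina (2024) showed that the weight-one dilated entropy has diameter-to-modulus ratio $\ln|\mathcal V|$, where $\mathcal V$ is the player's set of reduced pure strategies. This gives the rate $O(\sqrt{\ln|\mathcal V_1|\ln|\mathcal V_2|}/T)$. Soleymani et al. (2026) proved that $\ln|\mathcal V|$ is the optimal ratio for online learning on every sequence-form polytope.

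This constant is still large. Suppose the players alternate for $k$ turns, have $m$ actions per turn, and see each other's moves. Then
$$\sqrt{\ln|\mathcal V_1|\ln|\mathcal V_2|}\ \ge\ m^{(k-1)/2}\ln m,$$
and private chance signals only increase it.

In this paper we go below that barrier by letting each player's regularizer depend on the opponent's current strategy. A player then needs strong convexity only where the opponent actually takes the play. The cost is that the regularizer moves when the opponent does, and we pay for this with a larger weight on the preceding turn. Write $L=2+\ln m$, and let $N$ be the number of nodes. Our results are the following, where $C$ and $c$ are absolute constants.

- The rate $C^kL^{k-1/2}/T$ is attainable in every $k$-turn game, and the rate $C^kL^{2k-2}/T$ is attainable with closed-form $O(N)$-time iterations (Theorem 2 and Proposition 1). For fixed $k$, this replaces a polynomial in $N$ by a polylogarithm.
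- The first constant is optimal among regularizers, up to a factor $(C/c)^k$. On some trees with $O(\log N)$ turns, every regularizer needs a constant of order $N^{1/6}$ (Theorem 3).
- $\mathrm{RG}(j)=\mathrm{PSPACE}$ for every constant $j\ge2$ (Theorem 4). Feige and Kilian (1997) proved the case $j=2$, and Gutoski and Wu (2012) list the larger values as open.

Two lines of work are closest to ours. Sherman (2017) used an opponent-weighted regularizer for box-simplex games, and Jambulapati and Tian (2023) refined his method. These are two-turn games with a binary second move, and our bound recovers their logarithmic rate. Liu, Farina, and Ozdaglar (2025) introduced *bidilated* regularizers for EFGs, which are weighted by both players' reach probabilities, together with step sizes that grow with depth. They add these regularizers to the payoff to obtain best-iterate convergence of a policy-gradient method. Our construction uses both of their ideas, but as a DGF for the unmodified game.

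**Paper Outline.** Sections 2 and 3 give background on games and on first-order methods. Section 4 constructs the DGF. Section 5 presents the algorithm, its rate, and its implementation. Section 6 proves the lower bound, and Section 7 treats refereed games. The appendix contains the entropy estimates.

## 2. Preliminaries on Extensive-Form Games

Consider a game tree with $N$ nodes, leaf set $Z$, and payoffs $u:Z\to[-1,1]$ to Player 2. Let $c(h)>0$ be the product of the chance probabilities on the path to node $h$.

A *plan* of Player 1 is a nonnegative function $x$ on nodes that equals $1$ at the root, satisfies $x(h)=\sum_a x(ha)$ at her nodes, and satisfies $x(ha)=x(h)$ at all other nodes. Plans $y$ of Player 2 are defined likewise. Under perfect recall, a sequence-form strategy defines a plan linearly: $x(h)$ is the entry of the player's last sequence before $h$.

Let $\mathcal X$ and $\mathcal Y$ be compact convex sets of plans. The main case is that of the two sequence-form polytopes. The expected payoff is the bilinear form
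$$U(x,y)=\sum_{z\in Z}c(z)x(z)y(z)u(z).$$
The *gap* of $(x,y)$ is $\max_{v\in\mathcal Y}U(x,v)-\min_{w\in\mathcal X}U(w,y)$.

**Definition 1 (Turns).** The game has $k$ *turns* if there are node sets $H_1=\{\text{root}\},H_2,\dots,H_{k+1}=Z$ such that:

- each set meets every root-to-leaf path exactly once, and $H_{i+1}$ lies weakly below $H_i$;
- between $H_i$ and $H_{i+1}$, only chance and one player move, namely Player 1 for odd $i$ and Player 2 for even $i$.

A turn may be empty or contain many moves. Turns need not be observed by the players or aligned with information sets. We assume $k\ge2$.

For $h\in H_i$, let $E_h$ be the set of nodes of $H_{i+1}$ weakly below $h$, and put $c_h(e)=c(e)/c(h)$ for $e\in E_h$. We suppress $i$ in this notation. Define
$$m_i=\max_{h\in H_i}\sum_{e\in E_h}c_h(e),\qquad m=\max_i m_i,$$
and fix numbers $L_i\ge2+\ln m_i$, with equality unless stated otherwise. Always $1\le m_i\le N$. If a turn consists of one move surrounded by any number of chance moves, then $m_i$ is at most the number of actions.

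A plan $x$ of the player who owns turn $i$ defines a *kernel* at each $h\in H_i$:
$$p_h(e)=c_h(e)\frac{x(e)}{x(h)},\qquad p_h\in\Delta_h:=\{p\in\Delta(E_h):p\le c_h\}.$$
When $x(h)=0$, we fix an arbitrary $p_h\in\Delta_h$. A pair of plans thus defines a Markov chain $h_1,\dots,h_{k+1}$ with $\Pr[h_i=h]=c(h)x(h)y(h)$. We write $\mathbb E_{x,y}$ for its expectation.

## 3. Preliminaries on First-Order Methods

The usual analyses of $1/T$ methods require the curvature of the regularizer to dominate the bilinear form. The constant in the rate is then the *range* $\sup r-\inf r$ of the regularizer. We compare regularizers through a weak form of this requirement.

**Definition 2 (Valid regularizer).** A convex function $r:\mathcal X\times\mathcal Y\to\mathbb R$ is *valid* for a game tree if, for every payoff function $u:Z\to[-1,1]$,
$$\frac14\sum_{\epsilon,\epsilon'\in\{\pm1\}}r(x+\epsilon\xi,\,y+\epsilon'\zeta)-r(x,y)\ \ge\ |U(\xi,\zeta)|\tag{1}$$
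whenever $x\pm\xi\in\mathcal X$ and $y\pm\zeta\in\mathcal Y$.

Each of the following conditions, if it holds for every payoff function, implies validity.

- *Strong convexity.* Suppose $r=d_x+d_y$, where the summands are 1-strongly convex for norms in which $U$ has operator norm at most $1$. The left side of (1) is then at least $(\|\xi\|^2+\|\zeta\|^2)/2$.
- *Area convexity* (Sherman 2017). Up to a constant factor, this says that $r$ is convex and that its mean over any three points exceeds its value at their centroid by at least $\frac13|U(\xi_1,\zeta_2)-U(\xi_2,\zeta_1)|$. Here $(\xi_1,\zeta_1)$ and $(\xi_2,\zeta_2)$ are two sides of the triangle. Apply this to $(x+\xi,y+\zeta)$, $(x-\xi,y)$, $(x,y-\zeta)$, average over the signs of $\xi$ and $\zeta$, and use convexity.
- *Convexity of $r+U$ and $r-U$.* Add the midpoint inequalities along the two diagonals of the rectangle in (1).

## 4. The Turn-Weighted Entropy Distance-Generating Function

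Let $\operatorname{Hel}(p,q)=\|\sqrt p-\sqrt q\|_2$. For probability distributions,
$$\operatorname{Hel}(p,q)^2\le2,\qquad \operatorname{Hel}(p,q)^2\le\|p-q\|_1\le2\operatorname{Hel}(p,q).$$
We need local regularizers whose curvature controls both this distance and the change in their own value.

**Definition 3 (Admissible local regularizers).** Let $2\le\rho_i\le\nu_i$. Continuous functions $\phi_h:\Delta_h\to[0,\rho_i]$, for $h\in H_i$ and $i\le k$, are *admissible* if, for all $p,q\in\Delta_h$ and $\lambda\in[0,1]$,
$$\lambda\phi_h(p)+(1-\lambda)\phi_h(q)-\phi_h(\lambda p+(1-\lambda)q)\ \ge\ \lambda(1-\lambda)\,\delta_h(p,q),\tag{2}$$
where
$$\delta_h(p,q):=\max\Big\{\operatorname{Hel}(p,q)^2,\ \frac{(\phi_h(p)-\phi_h(q))^2}{\nu_i}\Big\}.$$

Note that $\delta_h\le\rho_i\le\nu_i$. Our two examples are built from the shifted negative entropy
$$s_h(p)=L_i+\sum_{e\in E_h}p(e)\ln\frac{p(e)}{c_h(e)}.$$
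For an empty turn, $\Delta_h$ is a single point and we set $s_h=0$ instead. The following lemma is proved in the appendix.

**Lemma 1.** *Both of the following choices are admissible:*

- *the **plain** choice $\phi_h=s_h$, with $\rho_i=L_i$ and $\nu_i=8L_i^2$;*
- *the **squared** choice $\phi_h=s_h+s_h^2/L_i$, with $\rho_i=2L_i$ and $\nu_i=9L_i$.*

*For the squared choice, $\phi_h-s_h$ and $6L_is_h-\phi_h$ are convex.*

**Definition 4 (Turn-weighted DGF).** Let $K=2^{15}$, and define
$$\alpha_k=1,\qquad \alpha_{i-1}=K\nu_i\alpha_i,\qquad \eta=\sqrt{\nu_k},\qquad R=\sum_{i=1}^k\rho_i\alpha_i,\qquad \Theta=R/\eta.$$
For admissible local regularizers, the *turn-weighted DGF* is
$$r(x,y)=\sum_{i=1}^k\alpha_i\sum_{h\in H_i}c(h)x(h)y(h)\,\phi_h(p_h).$$

The function $r$ is continuous and satisfies $0\le r\le R$. It does not depend on the payoffs.

**Comparing two profiles.** The next three lemmas concern a *base* profile $(x,y)$ with kernels $p$ and a second profile $(x',y')$ with kernels $p'$. We call the four profiles in $\{x,x'\}\times\{y,y'\}$ the *corners*. Write $\delta_h=\delta_h(p_h,p'_h)$, and set
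$$a_i^2=\mathbb E_{x,y}[\delta_{h_i}],\qquad b_i=\sum_{j<i}a_j,$$
$$\mathcal E_1(x,x'\mid y)=\sum_{i\text{ odd}}\alpha_ia_i^2,\qquad \mathcal E_2(y,y'\mid x)=\sum_{i\text{ even}}\alpha_ia_i^2.$$
We call $\mathcal E=\mathcal E_1+\mathcal E_2$ the *energy* of the pair. Let $P_i$ be the law of $h_i$ under the base profile.

**Lemma 2.** *If $Q_i$ is the law of $h_i$ under any corner, then $\operatorname{Hel}(P_i,Q_i)\le b_i$. Moreover,*
$$B:=\sum_{i=1}^k\nu_i\alpha_ib_i^2\le\frac2K\,\mathcal E.$$

*Proof.* Let $q\in\{p,p'\}$ be the corner's kernel in turn $i$. Since the sets $E_h$ are disjoint,
$$\operatorname{Hel}(P_ip,P_iq)\le a_i,\qquad \operatorname{Hel}(P_iq,Q_iq)=\operatorname{Hel}(P_i,Q_i).$$
The first claim follows by the triangle inequality and induction on $i$.

For the second claim, $b_1=0$, and for $i\ge2$,
$$\sqrt{K\nu_i\alpha_i}\,b_i=\sqrt{\alpha_{i-1}}\,b_i\le\sum_{j\le i-1}K^{-(i-1-j)/2}\sqrt{\alpha_j}\,a_j.$$
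Young's convolution inequality gives $KB\le(1-K^{-1/2})^{-2}\mathcal E\le2\mathcal E$. ∎

**Strong convexity.** We measure curvature in $x$ by
$$J_1(x,x'\mid y)=r(x,y)+r(x',y)-2r\big(\tfrac{x+x'}2,y\big),$$
and we define $J_2(y,y'\mid x)$ in the same way.

**Lemma 3.** *The function $r$ is convex in $x$. For $\tilde y\in\{y,y'\}$,*
$$\mathcal E_1(x,x'\mid y)\le4J_1(x,x'\mid\tilde y)+\frac8K\mathcal E,\tag{3}$$
$$\mathcal E_1(x',x\mid y)\le3\,\mathcal E_1(x,x'\mid y).\tag{4}$$
*The same statements hold for Player 2.*

*Proof.* The even turns contribute a linear function of $x$. In an odd turn, the kernel of $(x+x')/2$ at $h$ is the average of $p_h$ and $p'_h$ with weights proportional to $x(h)$ and $x'(h)$. Let $Q_i$ and $Q'_i$ be the laws of $h_i$ under $(x,\tilde y)$ and $(x',\tilde y)$. By (2) and the inequality $ab/(a+b)\ge\frac12\min\{a,b\}$,
$$J_1(x,x'\mid\tilde y)\ \ge\ \frac12\sum_{i\text{ odd}}\alpha_i\sum_{h\in H_i}\min\{Q_i(h),Q'_i(h)\}\,\delta_h.$$
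Thus $r$ is midpoint convex in $x$, and hence convex in $x$ by continuity.

Pointwise on $H_i$,
$$P_i\le2\min\{Q_i,Q'_i\}+2\big(\sqrt{P_i}-\sqrt{Q_i}\big)^2+2\big(\sqrt{P_i}-\sqrt{Q'_i}\big)^2.$$
Multiply by $\alpha_i\delta_h$, and sum over $h$ and odd $i$. Lemma 2 and $\delta_h\le\nu_i$ give $\mathcal E_1\le4J_1+4B$, which proves (3).

For (4), take $y'=y$, so that $\mathcal E=\mathcal E_1$. The pointwise bound $Q'_i\le2P_i+2(\sqrt{P_i}-\sqrt{Q'_i})^2$ gives
$$\mathcal E_1(x',x\mid y)\le2\mathcal E_1+2B\le3\mathcal E_1.\qquad∎$$

**Interaction between the players.** The next lemma is the central estimate. It bounds the mixed differences of the regularizer and of the payoff at once.

**Lemma 4.** *Let $|\beta|\le\eta$ and $\Phi=r+\beta U$. Then*
$$\square:=\Phi(x',y')-\Phi(x,y')-\Phi(x',y)+\Phi(x,y)$$
*satisfies $|\square|\le\mathcal E/20$.*

*Proof.* We use the performance-difference identity of reinforcement learning (Kakade and Langford 2002), which we derive as we go. Define the continuation values of $(x',y')$ by $V_{k+1}=\beta u$ and
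$$V_i(h)=\alpha_i\phi_h(p'_h)+\langle p'_h,V_{i+1}\rangle\qquad(h\in H_i),$$
so that $V_1(\text{root})=\Phi(x',y')$. Put
$$g_i(h)=\alpha_i\big(\phi_h(p'_h)-\phi_h(p_h)\big)+\langle p'_h-p_h,V_{i+1}\rangle.$$
For a corner $(\tilde x,\tilde y)$ with kernels $q$, telescoping gives
$$\Phi(x',y')-\Phi(\tilde x,\tilde y)=\sum_i\mathbb E_{\tilde x,\tilde y}\big[V_i(h_i)-\alpha_i\phi_{h_i}(q_{h_i})-V_{i+1}(h_{i+1})\big].$$
The $i$th term is $\mathbb E_{\tilde x,\tilde y}[g_i(h_i)]$ if the corner uses $p$ in turn $i$, and it is zero if the corner uses $p'$. Add the identities for $(x,y')$ and $(x',y)$, and subtract the one for $(x,y)$. This yields
$$\square=\sum_{i=1}^k\langle Q_i-P_i,\,g_i\rangle,\tag{5}$$
where $Q_i$ is the law of $h_i$ under $(x,y')$ for odd $i$ and under $(x',y)$ for even $i$.

We next bound $g_i$. We claim that $|V_{i+1}|\le\alpha_i\sqrt{\nu_i}$. For $i=k$, this is the definition of $\eta$. For $i<k$, the inequalities $\eta\le\alpha_{k-1}/K$ and $\rho_j\alpha_j\le\alpha_{j-1}/K$ give
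$$|V_{i+1}|\le\eta+\sum_{j>i}\rho_j\alpha_j\le3\alpha_i/K,$$
which proves the claim. By the definition of $\delta_h$, it follows that
$$|g_i(h)|\le3\alpha_i\sqrt{\nu_i\delta_h}\le3\alpha_i\nu_i.$$

Finally, pointwise,
$$|Q_i-P_i|\le2\sqrt{P_i}\,\big|\sqrt{Q_i}-\sqrt{P_i}\big|+\big(\sqrt{Q_i}-\sqrt{P_i}\big)^2.$$
Insert this in (5), and apply Cauchy–Schwarz and Lemma 2:
$$|\square|\le\sum_i\big(6\alpha_i\sqrt{\nu_i}\,a_ib_i+3\alpha_i\nu_ib_i^2\big)\le6\sqrt{\mathcal EB}+3B\le\Big(6\sqrt{2/K}+\frac6K\Big)\mathcal E\le\frac{\mathcal E}{20}.\qquad∎$$

**Validity and diameter.** The two estimates combine to give joint convexity.

**Theorem 1.** *The function $r/\eta$ is valid and has range at most $\Theta$. With $C=9K$,*
$$\Theta\le C^k\,L_1L_2\cdots L_{k-1}\sqrt{L_k}\quad\text{for the squared choice},$$
$$\Theta\le C^k\,L_1L_2^2\cdots L_{k-1}^2L_k\quad\text{for the plain choice}.$$

*Proof.* We have $R\le2\rho_1\alpha_1=2\rho_1\prod_{i\ge2}K\nu_i$. The bounds on $\Theta$ follow from Lemma 1.

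For validity, it suffices by Section 3 to show that $\Phi=r+\beta U$ is midpoint convex whenever $|\beta|\le\eta$. Take the base $(x,y)$ and the two profiles $(x+\xi,y+\zeta)$ and $(x-\xi,y-\zeta)$. Denote their mixed differences by $\square^\pm$ and their energies by $\mathcal E^\pm$. Then
$$\Phi(x+\xi,y+\zeta)+\Phi(x-\xi,y-\zeta)-2\Phi(x,y)=J+\square^++\square^-,$$
where $J=J_1(x+\xi,x-\xi\mid y)+J_2(y+\zeta,y-\zeta\mid x)$.

Put $J^\pm=J_1(x,x\pm\xi\mid y)+J_2(y,y\pm\zeta\mid x)$. Convexity of $r$ in each argument gives $J^++J^-\le J$. Inequality (3), applied to both players, gives $\mathcal E^\pm\le4J^\pm+16\mathcal E^\pm/K$, so $\mathcal E^\pm\le5J^\pm$. By Lemma 4, $|\square^+|+|\square^-|\le J/4$. The midpoint difference of $\Phi$ is therefore nonnegative. ∎

## 5. Convergence Rate and Implementation

Minimizing $r$ plus a linear function over both players at once has no evident closed form, so we let the players update in alternation. The method is a dual-averaging form of the primal-dual iteration of Chambolle and Pock (2011), in which each player's regularizer is evaluated at the opponent's latest strategy.

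**Algorithm 1.** Choose $y_0\in\mathcal Y$ and a tolerance $\tau\ge0$. Write $X_t=\sum_{s=1}^tx_s$ and $Y_t=\sum_{s=1}^ty_s$, with $Y_0=0$. For $t=1,\dots,T$:

1. Choose $x_t\in\mathcal X$ minimizing $f_t(x)=\eta\,U(x,Y_{t-1}+y_{t-1})+r(x,y_{t-1})$ to within $\tau$.
2. Choose $y_t\in\mathcal Y$ minimizing $\hat f_t(y)=-\eta\,U(X_t,y)+r(x_t,y)$ to within $\tau$.

Return $(X_T/T,\,Y_T/T)$.

**Theorem 2.** *The output of Algorithm 1 has gap at most $4\Theta/T+4\tau$.*

*Proof.* Fix $w\in\mathcal X$ and $v\in\mathcal Y$. Summing $\sum_tU(x_t,y_t)$ by parts in each argument gives
$$\begin{aligned}U(X_T,v)-U(w,Y_T)={}&U(X_T,v-y_T)+U(x_T-w,Y_T)\\&+\sum_{t<T}\big[U(X_t,y_{t+1}-y_t)-U(x_{t+1}-x_t,Y_t)\big].\end{aligned}\tag{6}$$
Approximate optimality of $y_T$ and $x_T$ bounds the first two terms:
$$\eta\,U(X_T,v-y_T)\le r(x_T,v)-r(x_T,y_T)+\tau,\qquad \eta\,U(x_T-w,Y_T)\le R+4\eta+\tau.\tag{7}$$
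The term $4\eta$ accounts for $\eta\,U(x_T-w,y_T-y_{T-1})$.

For $t<T$, define
$$J_t=J_1(x_t,x_{t+1}\mid y_{t-1}),\qquad \hat J_t=J_2(y_t,y_{t+1}\mid x_t).$$
Comparing $x_t$ with the midpoint of $x_t$ and $x_{t+1}$ gives $f_t(x_{t+1})-f_t(x_t)\ge J_t-2\tau$. In the same way, $\hat f_t(y_{t+1})-\hat f_t(y_t)\ge\hat J_t-2\tau$.

We use two instances of Lemma 4:

- $\square_t$ and $W_t$ are the mixed difference and energy for the base $(x_t,y_t)$, the second profile $(x_{t+1},y_{t-1})$, and $\beta=\eta$;
- $\hat\square_t$ and $\hat W_t$ are those for the base $(x_{t+1},y_t)$, the second profile $(x_t,y_{t+1})$, and $\beta=0$.

The two optimality inequalities rearrange to
$$\begin{aligned}-\eta\,U(x_{t+1}-x_t,Y_t)&\le r(x_{t+1},y_t)-r(x_t,y_t)+\square_t-J_t+2\tau,\\ \eta\,U(X_t,y_{t+1}-y_t)&\le r(x_{t+1},y_{t+1})-r(x_{t+1},y_t)+\hat\square_t-\hat J_t+2\tau.\end{aligned}$$
The values of $r$ telescope. Put $W=\sum_{t<T}(W_t+\hat W_t)$ and $J=\sum_{t<T}(J_t+\hat J_t)$. Then (6), (7), and Lemma 4 give
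$$\eta\big[U(X_T,v)-U(w,Y_T)\big]\le2R+4\eta+4T\tau+\frac W{20}-J.\tag{8}$$

It remains to bound $W$ by $J$. Let
$$F_t=\mathcal E_1(x_t,x_{t+1}\mid y_t),\qquad \hat F_t=\mathcal E_2(y_t,y_{t+1}\mid x_{t+1}).$$
By (4),
$$W_t=F_t+\mathcal E_2(y_t,y_{t-1}\mid x_t)\le F_t+3\hat F_{t-1}\qquad(t\ge2),$$
$$\hat W_t=\hat F_t+\mathcal E_1(x_{t+1},x_t\mid y_t)\le\hat F_t+3F_t.$$
Also $W_1\le F_1+R$, because $\delta_h\le\rho_i$. Hence $W\le4\sum_{t<T}(F_t+\hat F_t)+R$.

By (3), $F_t\le4J_t+8W_t/K$ and $\hat F_t\le4\hat J_t+8\hat W_t/K$. Therefore $W\le16J+32W/K+R$, which implies $W\le17J+2R$.

Since $k\ge2$, we have $4\eta\le R$. The right side of (8) is thus at most $4R+4T\tau$. Divide by $\eta T$ and use $\eta\ge1$. ∎

**Dilatability and "nice"ness.** Farina, Kroer, and Sandholm (2021) call a DGF *nice* if its value, gradient, and smoothed support function can be computed exactly in linear time. Their regularizer is nice because it agrees with a dilated entropy on the polytope. A similar identity holds here once the opponent's strategy is fixed. We count arithmetic operations, exponentials, and logarithms at unit cost.

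**Proposition 1.** *Let $\mathcal X,\mathcal Y$ be sequence-form polytopes, and let $y_0$ be fully mixed. With the plain choice, each iteration of Algorithm 1 can be performed exactly in $O(N)$ time. With the squared choice and $0<\tau\le1$, it can be performed in $O(NL\log(R/\tau))$ time, where $L=\max_iL_i$. In both cases an iteration uses one product with the payoff matrix and one with its transpose.*

*Proof.* We treat the update of $x$ against a fully mixed $y$. The other update is symmetric. Denote by $x_{ja}$ the entry for action $a$ at information set $j$, and by $x_{\pi(j)}$ the entry for the parent sequence of $j$.

*Plain choice.* In an odd turn, $\ln(p_h(e)/c_h(e))=\ln(x(e)/x(h))$. This is the sum of $\ln(x_{ja}/x_{\pi(j)})$ over Player 1's moves from $h$ to $e$. Collecting terms gives
$$f_t(x)=\langle\ell,x\rangle+\sum_j\omega_j\sum_{a\in A_j}x_{ja}\ln\frac{x_{ja}}{x_{\pi(j)}},\qquad \omega_j=\sum_{v\in j}\alpha_{i(v)}c(v)y(v)>0,\tag{9}$$
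where $i(v)$ is the turn in which the move at node $v$ is made. Each node is an exit of at most one nonempty turn, so $\ell$ and $\omega$ can be computed in $O(N)$ time.

The function (9) is a linear term plus a dilated entropy. It is minimized by the bottom-up recursion of Hoda et al. (2010):
$$G_{ja}=\ell_{ja}+\sum_{j':\pi(j')=ja}\gamma_{j'},\qquad \gamma_j=-\omega_j\ln\sum_{a}e^{-G_{ja}/\omega_j},\qquad \frac{x_{ja}}{x_{\pi(j)}}=e^{(\gamma_j-G_{ja})/\omega_j}.\tag{10}$$
The minimizer is fully mixed.

*Squared choice.* Let $d(x)$ be the odd-turn part of $r(x,y)$ with $\phi_h$ replaced by $s_h$ and the weights $\alpha_i$ unchanged. It has the form (9) and takes values in $[0,R]$. Perspectives of convex functions are convex, so Lemma 1 shows that $f_t-d$ and $\kappa d-f_t$ are convex for $\kappa=6L$.

We apply the Bregman gradient method (Bauschke, Bolte, and Teboulle 2017; Lu, Freund, and Nesterov 2018). With $D$ the Bregman divergence of $d$, it is
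$$w^0=\arg\min_{\mathcal X} d,\qquad w^{n+1}=\arg\min_{w\in\mathcal X}\big\{\langle\nabla f_t(w^n),w\rangle+\kappa D(w\|w^n)\big\}.$$
Each step takes $O(N)$ time by (10) and returns a fully mixed point. For a minimizer $w^*$ of $f_t$, the two convexity properties and the three-point identity give
$$0\le f_t(w^{n+1})-f_t(w^*)\le(\kappa-1)D(w^*\|w^n)-\kappa D(w^*\|w^{n+1}).$$
Since $D(w^*\|w^0)\le R$, the error after $n\ge1$ steps is at most $\kappa(1-1/\kappa)^nR$. ∎

**Corollary 1.** *Fix $k\ge2$. In a $k$-turn zero-sum EFG with perfect recall, a profile with gap at most $\varepsilon$ can be computed with $O(L^{k-1/2}/\varepsilon)$ payoff-gradient evaluations and in time $\tilde O(N/\varepsilon)$. Here $L=2+\ln m\le2+\ln N$.*

For growing $k=o(\log N/\log\log N)$, the plain choice still runs in time $N^{1+o(1)}/\varepsilon$. In matrix games, or in games with many turns and few observations, the bound of Fan, Kroer, and Farina (2024) can be smaller than ours. Both constants can be computed in linear time, so one can always run the better method.

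**Remark 1.** Theorem 2 does not use perfect recall. It also applies to ex-ante coordinated team equilibria: treat the team as one player, and let $\mathcal X$ be the convex hull of the plans of its joint pure strategies. We do not claim linear-time iterations in that setting.

## 6. A Matching Lower Bound

One might hope for a regularizer whose range is polylogarithmic on every game tree. The next theorem rules this out, and shows that the exponent $k-\frac12$ is exact.

**Theorem 3.** *For all $k\ge2$ and $n\ge1$, there is a $k$-turn game tree with perfect recall, no chance moves, and $m\le n4^n$, on which every valid regularizer has range at least*
$$\frac{\sqrt n}{5}\Big(\frac n2\Big)^{k-1}.$$
*The tree has $n8^n(n2^n)^{k-2}$ leaves.*

We test convexity against martingales, as in the theory of uniformly convex spaces (Pisier 1975). The construction is reminiscent of the search for a first disagreement in refereed games.

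*Proof.* A *walk* is a finite martingale in $\mathcal X\times\mathcal Y$ with a deterministic starting point, some of whose steps are designated as *scoring*. Conditionally on the past, a scoring step has increment $(\epsilon\xi,\epsilon'\zeta)$, where $\xi,\zeta$ are fixed and $\epsilon,\epsilon'$ are independent fair signs. It earns
$$\max_u|U(\xi,\zeta)|=\sum_{z\in Z}|\xi(z)||\zeta(z)|.$$
The *score* of the walk is its expected total earnings. A valid $r$ increases in expectation by at least the earnings on a scoring step, and it does not decrease in expectation on any other step. Its range is therefore at least the score.

*A starting walk.* In the tree $G_0$, Player 2 picks a string in $\{0,1\}^n$, and Player 1 then picks a bit without seeing it. Both start from the uniform distribution. Let $l=\lceil\sqrt{2n}\rceil$.

In each of $n$ steps, Player 2 fixes his next bit at random. Independently, Player 1 changes her probability by $\pm1/(2l)$, unless it has already reached $0$ or $1$. Until that happens, each step earns $1/l$. By Kolmogorov's inequality, it happens within $n$ steps with probability at most $n/l^2\le1/2$. The score is thus at least $n/(2l)\ge\sqrt n/5$.

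*Adding a turn.* Let $G$ be a tree whose first turn belongs to Player 2, with a walk of score $\Gamma$. Define $G^+$ as follows. Player 1 publicly picks $a\in\{0,1\}^n$, Player 2 publicly picks $i\in\{1,\dots,n\}$, and a copy of $G$ is played. The choice of $i$ merges with the first turn of $G$, so $G^+$ has one more turn than $G$. We construct a walk in $G^+$ with score at least $n\Gamma/2$.

Take $n$ independent copies of the walk in $G$, with endpoints $(X^i,Y^i)$, and an independent uniform string $a^*\in\{0,1\}^n$. Let $\iota(a)$ be the first index at which $a$ differs from $a^*$, and set $\iota(a^*)=n$. Consider the following random profile. Player 1 picks $a^*$, Player 2 answers each $a$ with $\iota(a)$, and in copy $(a,i)$ they play $(X^i,Y^i)$. At a leaf $z$ of that copy, their plans equal
$$\mathbf 1[a=a^*]\,X^i(z)\qquad\text{and}\qquad\mathbf 1[\iota(a)=i]\,Y^i(z).$$

Reveal the randomness in this order: the steps of walk 1, then $a^*_1$, then the steps of walk 2, then $a^*_2$, and so on. The conditional expectations of the two plans form a walk in $G^+$. By independence, a scoring step of walk $i$ becomes a scoring step in $G^+$, with its earnings multiplied by
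$$\sum_a\Pr[a^*=a\mid a^*_{<i}]\,\Pr[\iota(a)=i\mid a^*_{<i}].\tag{11}$$
The first factor is supported on strings that agree with $a^*$ before position $i$. For these strings the second factor is at least $1/2$. Hence (11) is at least $1/2$, and the total score is at least $n\Gamma/2$.

*The two-turn tree.* The tree $G_0^+$ has three turns, and we remove the last one by having Player 1 commit to her bits in advance. In the resulting tree $G_2$, she picks $a$ together with a hidden vector $\sigma\in\{0,1\}^n$. Player 2 sees $a$, and picks $i$ and his string.

Use the same random profile, with the bits $\sigma_i$ drawn independently from the distributions $X^i$. Under every conditional expectation, the law of $\sigma$ remains a product. In a scoring step of walk $i$, the factors belonging to the other bits sum to one, so the earnings are unchanged. Thus $G_2$ has a walk of score at least $(n/2)\sqrt n/5$.

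Finally, obtain $G_{k+1}$ from $G_k$ by exchanging the names of the players and applying $G\mapsto G^+$. Every turn of $G_k$ has at most $n4^n$ exits. Each application multiplies the number of leaves by $n2^n$ and the score by at least $n/2$. ∎

By Theorems 1 and 3, for $m\ge4$, the smallest possible range on the worst $k$-turn tree lies between
$$c^k(\log m)^{k-1/2}\qquad\text{and}\qquad C^k(\log m)^{k-1/2}$$
for absolute constants $c,C>0$. Taking $n=4$ gives trees with $4\cdot64^k$ leaves on which the range is at least $2^k/5=\Omega(N^{1/6})$.

**Remark 2.** Tailoring the regularizer to the payoffs saves at most a factor of order $\sqrt{\log m}$, apart from the base of the exponential in $k$. Replace $G_0$ by matching pennies, and let a scoring step earn $|U(\xi,\zeta)|$ for this one payoff function. A single step from the uniform profile to a random pure profile earns $1$. The same proof then gives the bound $(n/2)^{k-1}$ for convex regularizers that satisfy (1) for these payoffs only.

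## 7. Refereed Games

In a *refereed game*, a randomized polynomial-time verifier exchanges private messages with two competing provers. Under optimal play, it accepts with probability at least $2/3$ on inputs in the language and at most $1/3$ on other inputs. In the convention of Gutoski and Wu (2012), $\mathrm{RG}(j)$ allows $j$ messages between the verifier and each prover.

Feige and Kilian (1997) proved that $\mathrm{RG}(2)=\mathrm{PSPACE}$, and that polynomially many messages give $\mathrm{EXP}$. Gutoski and Wu proved containment in $\mathrm{PSPACE}$ when the verifier talks first to one prover and then to the other. For classical verifiers, that is the case $k=2$ of the next theorem.

**Theorem 4.** *Fix $k$. Suppose a language has a refereed game in which the provers' messages form at most $k$ consecutive blocks, each sent by a single prover. Then the language is in $\mathrm{PSPACE}$. In particular, $\mathrm{RG}(j)=\mathrm{PSPACE}$ for every constant $j\ge2$.*

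*Proof.* Write $\mathrm{poly}$ for a polynomial in the input length. We may assume that the verifier tosses its coins first, that the schedule of messages is fixed, and that the provers send one bit at a time. The interaction is then a $k$-turn EFG with polynomial depth and $N\le2^{\mathrm{poly}}$ nodes. Its information sets are the provers' views, so it has perfect recall.

Use the plain choice, with every $L_i$ equal to a polynomially bounded integer that is at least $2+\ln N$. Set $\tau=1/100$. Since $k$ is fixed, $T=\mathrm{poly}$ iterations give a gap of at most $1/10$. The payoff of the output then determines membership in the language.

Represent each iterate by its table of behavioral probabilities, rounded to multiples of $2^{-b}$ in $[2^{-b},1-2^{-b}]$. Changing these probabilities by at most $\gamma$ changes each plan entry, and each kernel in $\ell_1$, by at most $2^{\mathrm{poly}}\gamma$. By (13) in the appendix, the objective then changes by at most $2^{\mathrm{poly}}\sqrt\gamma$, where the polynomial does not depend on $b$. So for some $b=\mathrm{poly}$, computing the exact minimizer's probabilities to within $O(2^{-b})$ meets the tolerance $\tau$.

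Given access to the earlier tables, one entry of the next table can be computed in polynomial space. Indeed, the coefficients in (9) are sums of at most $2^{\mathrm{poly}}$ terms of magnitude at most $2^{\mathrm{poly}}$, and $\omega_j\ge2^{-\mathrm{poly}}$. The recursion (10) has polynomial depth. In the maximum norm, $\gamma_j$ is 1-Lipschitz in $(G_{ja})_a$, and the resulting probabilities are $2/\omega_j$-Lipschitz. Depth-first evaluation with polynomially many bits therefore suffices, provided $\min_aG_{ja}$ is subtracted before exponentiating.

We do not store the tables, but recompute each entry when it is needed. This nests $2T$ computations, each using polynomial space. The final payoff is a sum over leaves and is computed in the same way.

A game in $\mathrm{RG}(j)$ has at most $2j$ blocks. The reverse inclusion follows from $\mathrm{RG}(2)=\mathrm{PSPACE}$. ∎

The restriction to constant $k$ cannot be relaxed to polynomial $k$ unless $\mathrm{PSPACE}=\mathrm{EXP}$. This is a second obstacle to a polylogarithmic rate on all games, independent of Theorem 3.

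## 8. Conclusions and Future Research

Regularizing the two players jointly removes the number of information sets from the $1/T$ convergence rate. What remains is one logarithmic factor per turn, with half a power for the last turn, and this dependence is optimal among valid regularizers.

Several questions remain open. Theorem 3 is a lower bound on regularizers, and we have not proved one for arbitrary algorithms with gradient access. The base of the exponential in $k$ is undetermined. Our value of $K$ is large, and we have not tested the method numerically.

It would also be useful to obtain linear-time steps on the scaled-extension polytopes that describe correlated and team equilibria. Finally, we do not know whether our dependence on the game can be combined with the $\tilde O(\varepsilon^{-2/3})$ query bound that Karmarkar, O'Carroll, and Sidford (2026) obtained for matrix games.

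## Appendix. Technical Results about the Local Regularizers

*Proof of Lemma 1.* Empty turns are trivial. Fix a nonempty turn and drop the indices $h$ and $i$. For a vector $0\le p\le c$, write $\ell(e)=\ln(c(e)/p(e))\ge0$, omitting the coordinates where $p(e)=0$.

**Range.** If $p\in\Delta_h$, Jensen's inequality gives $0\le\sum_ep(e)\ell(e)\le\ln m$. Hence $0\le s\le L$.

**Second moment.** Suppose $0\le p\le c$ and $\sum_ep(e)\le1$. The function $t^2e^{-t}$ decreases on $[2,\infty)$, and $L\ge2$. Splitting the sum according to whether $\ell(e)\le L$ gives
$$\sum_ep(e)\max\{1,\ell(e)^2\}\le L^2+m\,L^2\exp(-L)\le2L^2.\tag{12}$$

**Lipschitz bound.** For $p,q\in\Delta_h$, define $p_\theta$ by $\sqrt{p_\theta}=\theta\sqrt p+(1-\theta)\sqrt q$. This vector satisfies the hypotheses of (12). For $0<\theta<1$,
$$\frac d{d\theta}\sum_ep_\theta\ln\frac{p_\theta}c=2\sum_e\sqrt{p_\theta}\,(\sqrt p-\sqrt q)(1-\ell_\theta).$$
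Apply Cauchy–Schwarz and (12), and integrate over $\theta$, to obtain
$$|s(p)-s(q)|\le\sqrt8\,L\operatorname{Hel}(p,q).\tag{13}$$

**Curvature.** Let $\bar p=\lambda p+(1-\lambda)q$. Relative entropy dominates squared Hellinger distance, so
$$\begin{aligned}\lambda s(p)+(1-\lambda)s(q)-s(\bar p)&=\lambda\,\mathrm{KL}(p\|\bar p)+(1-\lambda)\,\mathrm{KL}(q\|\bar p)\\&\ge\lambda\operatorname{Hel}(p,\bar p)^2+(1-\lambda)\operatorname{Hel}(q,\bar p)^2\\&\ge\lambda(1-\lambda)\operatorname{Hel}(p,q)^2.\end{aligned}\tag{14}$$
Together, (13) and (14) prove that the plain choice is admissible.

For the squared choice, $\phi=\psi\circ s$ with $\psi(t)=t+t^2/L$. On $[0,L]$ we have $1\le\psi'\le3$ and $0\le\psi\le2L$. By (14), the left side of (2) is at least
$$\lambda(1-\lambda)\Big[\operatorname{Hel}(p,q)^2+\frac{(s(p)-s(q))^2}L\Big].$$
Since $(\phi(p)-\phi(q))^2\le9(s(p)-s(q))^2$, this proves (2) with $\nu=9L$.

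**Comparison with the entropy.** Differentiate at a positive point $p\in\Delta_h$ in a direction $v$ with $\sum_ev(e)=0$. Then $s'=-\sum_ev(e)\ell(e)$ and $s''=\sum_ev(e)^2/p(e)$. Cauchy–Schwarz and (12) give $(s')^2\le2L^2s''$. Therefore
$$s''\le\phi''=\Big(1+\frac{2s}L\Big)s''+\frac2L(s')^2\le(3+4L)s''\le6Ls''.$$
Positive points are dense in $\Delta_h$, so $\phi-s$ and $6Ls-\phi$ are convex on $\Delta_h$ by continuity. ∎
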